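\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Ramanujan complexes with complete skeleton in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\geq2$ and every sufficiently large $k$, we construct infinitely many $k$-regular $d$-dimensional simplicial complexes with complete $(d-1)$-skeleton that are Ramanujan: all nontrivial eigenvalues of the adjacency operator lie in the spectrum of the $k$-regular arboreal complex. The eigenvalues can even be kept at a fixed distance from both spectral edges, so that the arboreal Alon--Boppana bound fails in every dimension $d\geq2$. The complexes are random and contain planted M\"obius strips. The main ingredient is a sharp eigenvalue confinement theorem for randomly relabelled designs, which we prove by bounding the influence of the labels on spectral projections.
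\end{abstract}

\section{Introduction}

A $k$-regular graph is \emph{Ramanujan} if its nontrivial adjacency eigenvalues lie in the spectrum $[-2\sqrt{k-1},2\sqrt{k-1}]$ of the $k$-regular tree. By the Alon--Boppana theorem \cite{Ni91}, the upper endpoint cannot be lowered for any infinite family. Friedman \cite{Fr08} proved that random regular graphs satisfy this bound up to an error $o(1)$. Removing the error is a separate problem, which has been solved by arithmetic \cite{LPS88}, by interlacing polynomials \cite{MSS15}, and by edge universality \cite{HMY24}.

This paper treats the same problem for $d$-dimensional complexes on $n$ vertices with complete $(d-1)$-skeleton. The adjacency operator $A$ of such a complex acts on antisymmetric functions on the $(d-1)$-cells. For the Linial--Meshulam model \cite{LM06}, in which $d$-cells appear independently with probability $p$, Knowles and Rosenthal \cite{KR17} sharpened a result of Gundert and Wagner \cite{GW16} by confining the $\binom{n-1}{d}$ smallest eigenvalues to an interval of radius $(2+o(1))\sqrt{dnp(1-p)}$. Leibzirer and Rosenthal \cite{LR22} extended this to $np(1-p)\gg\log n$. These results need growing degrees. When every $(d-1)$-cell has the same bounded degree $k$, the role of the tree is played by the arboreal complex $T_{d,k}$ of Parzanchevski and Rosenthal \cite{PR17}. For $k\geq d+1$ its spectrum is \cite{Ro14,RT20}
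\begin{equation}\label{eq:I}
I_{d,k}:=[1-d-2r,\;1-d+2r],\qquad r:=\sqrt{d(k-1)} .
\end{equation}
We call a $k$-regular complex \emph{Ramanujan} if its nontrivial eigenvalues lie in $I_{d,k}$.

Our main result is that for every $d\geq2$ and every large $k$ there are arbitrarily large $k$-regular complexes with complete skeleton whose nontrivial eigenvalues lie in
\begin{equation}\label{eq:sketch}
[1-d-2r+\eta,\;1-d+2r-\eta],
\end{equation}
where $\eta>0$ does not depend on $n$. In particular, Ramanujan complexes exist in every dimension. Moreover, in contrast to graphs, the infinite tree-like complex is not the best possible expander. By letting $\eta$ tend to zero we also obtain Ramanujan complexes with few short cycles, for which $I_{d,k}$ is optimal. See Theorem \ref{thm:main} and Corollary \ref{cor:main}.

The closest earlier constructions are unions of random Latin squares \cite{LM15} and of random Steiner systems \cite{LLR19,RT20}. Garland's method \cite{Ga73} and Friedman's theorem bound the nontrivial eigenvalues of the latter by about $2d\sqrt{k}$, which exceeds \eqref{eq:I} by a factor $\sqrt d$. Their eigenvalue distribution fills out $I_{d,k}$ \cite{RT20}, so they do not satisfy \eqref{eq:sketch}. The arithmetic Ramanujan complexes of \cite{Li04,LSV05} are modelled on buildings and have bounded vertex degrees. In dimension two their spectral gap exceeds that of $T_{2,k}$, but they have a second band of eigenvalues near $-k$ \cite{GP19}, so for large $k$ they are not Ramanujan in the present sense. To our knowledge, no infinite family of Ramanujan complexes with complete skeleton and fixed degree was known for any $d\geq2$.

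The proof has two parts. The first uses the signs in $A$. When $d\geq2$, a closed walk can return to a cell with the opposite orientation, and it then contributes $-1$ to a moment of $A$. As for signed graphs \cite{BL06}, such walks can shrink the spectrum. In Section \ref{sec:tiles} we build a finite symmetric complex $Y$ whose shortest cycles are M\"obius strips of even length. We then superimpose a design made of copies of $Y$ and many Steiner systems, each with independently permuted vertices. The local limit of this complex has its spectrum in the interior of $I_{d,k}$.

The second part shows that there are no other eigenvalues. The matrix has order $n^d$ rows but depends on only $O(n\log n)$ random bits, and the designs are arbitrary. We therefore avoid the high moments of \cite{KR17,Fr08,Bo20}. A smoothed spectral projection $F$ changes little when the labels of a typical vertex are resampled: the total influence of all vertices is polylogarithmic. In Section \ref{sec:nb} we show that, for any $F$ with this property, weighted non-backtracking walks of length $(\log\log n)^2$ already exhibit square-root cancellation. This forces eigenvectors of outliers onto the sparse set where the complex is not tree-like, and Section \ref{sec:local} shows that this set carries no outliers.

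Several ingredients are borrowed. Non-backtracking operators with resolvent weights come from the theory of free products \cite{Wo00} and from Bordenave and Collins \cite{BC19}. The splitting of walks in Section \ref{sec:nb} is modelled on Haagerup's inequality \cite{Ha79}. Local resampling is used for regular graphs in \cite{BHY19}, and Lemma \ref{lem:energy}(1) is in the spirit of \cite{PMT16}. Lifts of complexes that blow up the vertices appear in \cite{BDM24}.

\section{Results}\label{sec:results}

Let $X$ be a pure $d$-dimensional simplicial complex. We refer to its $(d-1)$-cells as \emph{cells} and to its $d$-cells as \emph{faces}. The complex is \emph{$k$-regular} if every cell lies in exactly $k$ faces. A \emph{form} is an antisymmetric function on ordered cells, and $\langle f,f'\rangle$ is the sum of $ff'$ over unordered cells. For an ordered cell $\sigma$, let $\sigma^{a\to u}$ be obtained by replacing the $a$-th entry by $u$. The adjacency operator of \cite{KR17} is
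\[
(Af)(\sigma):=\sum_{u\,:\,\sigma\cup\{u\}\text{ is a face}}\ \sum_{a=1}^d f(\sigma^{a\to u}) .
\]
If $X$ is $k$-regular, then $\|A\|\leq dk$ and $k-A$ is the upper Laplacian. A coboundary $f$ satisfies $f(\sigma)=\sum_af(\sigma^{a\to u})$, so that $Af=kf$. The eigenvalues of $A$ on the orthogonal complement of the coboundaries are called \emph{nontrivial}.

A \emph{step} of a walk passes from $\sigma$ to $\sigma^{a\to u}$ through the face $\sigma\cup\{u\}$. A walk is \emph{non-backtracking} if consecutive steps use different faces. It is \emph{closed} if it ends at a reordering of its first cell, and its \emph{sign} is then the sign of that reordering.

\begin{thm}[Ramanujan complexes]\label{thm:main}
For every $d\geq2$ there exists $k_0$ with the following property. For all $k\geq k_0$ and $L\geq1$ there are $\eta>0$ and $n_*\in\mathbb N$ such that, for every sufficiently large $n\equiv d-1\pmod{n_*}$, some $k$-regular $d$-dimensional simplicial complex on $n$ vertices with complete $(d-1)$-skeleton satisfies the following.
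\begin{enumerate}
\item All nontrivial eigenvalues lie in $[1-d-2r+\eta,\,1-d+2r-\eta]$.
\item At most $n^{d-1/2}$ cells are the starting point of a closed non-backtracking walk of length between $1$ and $L$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Let $d\geq2$ and $k\geq k_0$. Among $k$-regular complexes with complete $(d-1)$-skeleton there exist
\begin{enumerate}
\item an infinite family for which the spectral gap of the upper Laplacian exceeds the arboreal value $(\sqrt{k-1}-\sqrt d)^2$ by a positive constant;
\item a sequence of Ramanujan complexes whose empirical spectral measures converge to the spectral measure of $T_{d,k}$, so that their extreme nontrivial eigenvalues converge to the endpoints of $I_{d,k}$.
\end{enumerate}
\end{cor}

\begin{rem}
We do not determine $k_0$, and the proof does not cover small degrees. The optimal spectral gap for given $d$ and $k$ also remains open.
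\end{rem}

We next describe the random complexes behind Theorem \ref{thm:main}.

\begin{defn}[Tiles]
A \emph{tile of degree $j$} is a finite $j$-regular $d$-complex whose automorphism group is transitive on cells and whose $1$-skeleton has no clique on $d+2$ vertices. The $d$-simplex is a tile of degree $1$.
\end{defn}

We use the existence of designs \cite{Ke14}, in the following form \cite[Theorem 1.1]{GKLO23}. For every $d$-uniform hypergraph $H$ there is $n_H$ such that, for all large $n\equiv d-1\pmod{n_H}$, the $d$-subsets of an $n$-set can be partitioned into copies of $H$. (The congruence ensures the divisibility conditions.)

Fix a tile $Y$ of degree $j<k$ and put $m:=k-j$. We use the \emph{colours} $0,1,\dots,m$. Let $Y_0:=Y$, and let $Y_1,\dots,Y_m$ be the simplex. Choose $Q>d+\binom{d^2+d}{d+1}$ such that, for each $i$, the $d$-subsets of a $Q$-set can be partitioned into the cell sets of copies of $Y_i$. Choose a family of $Q$-subsets of $[n]=\{1,\dots,n\}$, called \emph{blocks}, which covers every $d$-subset exactly once. In each block and for each $i$, fix such a partition into copies of $Y_i$.

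Let $\pi=(\pi_0,\dots,\pi_m)$ be independent uniform permutations of $[n]$. We call $\pi_i(v)$ the \emph{$i$-label} of the vertex $v$. The preimages under $\pi_i$ of the blocks, and of the copies of $Y_i$ in them, are the \emph{containers} and \emph{tiles of colour $i$}. Every cell lies in exactly one tile of each colour. Let $A_i$ be the adjacency operator of the union of the tiles of colour $i$.

A \emph{conflict} is a $(d+1)$-set contained in containers of two different colours. Suppose that a container of colour $i\geq1$ includes at least one but fewer than $Q-d$ conflicts. Then it has a partition into simplices none of which is a conflict, because a randomly permuted partition uses a given $(d+1)$-set with probability $1/(Q-d)$. We \emph{repair} the container by using the first such partition, in a fixed order on the partitions of its block. The union of all colours after these repairs is the random complex $X$. Faces are counted with multiplicity, so $X$ is always $k$-regular. From now on $A$ is its adjacency operator, while the tiles and the operators $A_i$ refer to the configuration before the repairs.

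By transitivity, $(z-A_{Y_i})^{-1}$ has a constant diagonal $G_i(z)$. For small $g$ define the $R$-transform $\cR_i$ by $G_i(1/g+\cR_i(g))=g$, and put
\begin{equation}\label{eq:K}
z_i(g):=\frac1g+\cR_i(g),\qquad K(g):=\frac1g+\sum_{i=0}^m\cR_i(g).
\end{equation}
Since $\|A_{Y_i}\|\leq dj$, the functions $\cR_i$ are analytic and bounded on a disc, with radius and bound depending only on $d$ and $j$. Moreover $\cR_i(0)=0$ and $\sum_i\cR_i'(0)=dk$. Let $g_*:=2/\sqrt{dk}$. For $k$ large in terms of $d$ and $j$, we have $K''(g)=2g^{-3}+O(k)$ on $0<|g|\leq g_*$, and $K'(\pm g_*)>0$. Thus $K$ is strictly convex on $(0,g_*]$ and strictly concave on $[-g_*,0)$, and the extrema
\[
x_+:=\min_{0<g\leq g_*}K(g),\qquad x_-:=\max_{-g_*\leq g<0}K(g)
\]
are attained at interior points.

\begin{thm}[Eigenvalue confinement]\label{thm:conf}
For all $d\geq2$ and $j\geq1$ there exists $k_0(d,j)$ such that the following holds for every $k\geq k_0(d,j)$, every tile $Y$ of degree $j$ and every $\varepsilon>0$. With probability tending to one, $X$ has no repeated faces and all its nontrivial eigenvalues lie in $[x_--\varepsilon,\,x_++\varepsilon]$.
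\end{thm}

For a regular complex, let $B_s$ be defined like $A^s$, but with the sum restricted to non-backtracking walks. Then $B_s(\sigma,\sigma)$ is the signed number of closed non-backtracking walks of length $s$ from $\sigma$.

\begin{prop}[Tiles with negative cycles]\label{prop:tiles}
For every $d\geq2$ there exists $j$ such that, for every odd $p\geq3$, there is a tile of degree $j$ which has no closed non-backtracking walk of positive length less than $8dp$, and for which
\[
\gamma(t):=\sum_{s\geq1}B_s(\sigma,\sigma)\,t^s<0\qquad\text{whenever }0<|t|\leq\tfrac12(dj)^{-3}.
\]
\end{prop}

\paragraph{Conventions.}
The phrase ``$k$ is large'' always means large in terms of $d$ and $j$ alone. Asymptotic notation in $n$ refers to $n\to\infty$ with $d,k,Y,Q,\varepsilon$ fixed, and constants $C$ may depend on these parameters. We set
\[
R:=\lceil(\log\log n)^2\rceil,\qquad \beta:=\log^2n .
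\]
Then $C^R=n^{o(1)}$, and $\theta^R\beta^C\to0$ for every fixed $\theta\in(0,1)$.

\section{Proof of Theorem \ref{thm:main}}

Here we assume Theorem \ref{thm:conf} and Proposition \ref{prop:tiles}, as well as Lemma \ref{lem:explore} below.

The adjacency operator of a single face satisfies $A_\tau^2=d-(d-1)A_\tau$. In a $j$-regular complex this gives $B_1=A$, $B_2=(A+d-1)B_1-dj$, and
\begin{equation}\label{eq:rec}
B_{s+1}=(A+d-1)B_s-d(j-1)B_{s-1}\qquad(s\geq2).
\end{equation}
Summing the recursion, we obtain for small $t$
\begin{equation}\label{eq:gen}
\Bigl(\frac1{g(t)}+jdt-A\Bigr)^{-1}=g(t)\sum_{s\geq0}B_st^s,\qquad g(t):=\frac{t}{(1+t)(1-dt)} .
\end{equation}
For the simplex, $B_s(\sigma,\sigma)=0$ for all $s\geq1$. Hence $\cR_i(g(t))=dt$ for $i\geq1$.

Let $Y$ be the tile of Proposition \ref{prop:tiles}, with $8dp>L$. Its degree does not depend on $p$, so neither does the lower bound on $k$. Take $t=\pm1/r$ and $g=g(t)$. For large $k$ we have $|g|<g_*$ and $\gamma(t)<0$, and \eqref{eq:gen} reads $G_0(1/g+jdt)=g\,(1+\gamma(t))$. The function $G_0$ is decreasing on each component of $\{|z|>dj\}$. Therefore $\cR_0(g)<jdt$ if $t>0$, and $\cR_0(g)>jdt$ if $t<0$. On the other hand,
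\[
\frac1g+kdt=\frac1t+1-d+d(k-1)t=1-d\pm2r .
\]
It follows that $x_+<1-d+2r$ and $x_->1-d-2r$. By Theorem \ref{thm:conf} with $\varepsilon$ small, (1) holds with probability tending to one.

By Lemma \ref{lem:explore} and Markov's inequality, with probability tending to one all but $n^{d-1/2}$ cells are $4R$-good in the sense of Section \ref{sec:local}. Near such a cell, $X$ consists of tiles glued along cells in the pattern of a tree. A short closed non-backtracking walk from it would contain a closed non-backtracking walk inside one tile, whose length is at least $8dp>L$. This proves (2). \hfill$\square$

\medskip
Part (1) of Corollary \ref{cor:main} follows because $k-(1-d+2r)=(\sqrt{k-1}-\sqrt d)^2$. For part (2), let $L\to\infty$ slowly. By \eqref{eq:rec}, $A^s$ is a linear combination of $B_0,\dots,B_s$ with coefficients depending only on $d$, $k$ and $s$. So the moments of the empirical spectral measure converge to those of $T_{d,k}$.

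\section{Construction of the tiles}\label{sec:tiles}

In this section we prove Proposition \ref{prop:tiles}. The \emph{incidence graph} of a complex is the bipartite graph which joins each face to its cells. A step of a walk crosses two of its edges.

\paragraph{The strip.}
Start from an ordered cell. For $t=1,\dots,8d$, replace the entry in position $t$ (modulo $d$) by a new vertex, and record the face through which this step passes. Then glue the last ordered cell to the first, with the first two entries exchanged. Call the resulting complex $M$.

Each vertex of $M$ lies in a cyclic interval of at most $d+2<8d/3$ faces. Pairwise intersecting intervals of this length have a common point. So every clique lies in a face, and there is no clique on $d+2$ vertices. Only consecutive faces share a cell. Hence the incidence graph of $M$ is one cycle, the \emph{core}, with pendant cells. The walk around the core has length $8d$ and sign $-1$.

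\paragraph{The base.}
By a theorem of Herwig \cite{He98}, a finite graph with no clique on $d+2$ vertices is an induced subgraph of a finite graph $\Lambda$ with no such clique, in such a way that every isomorphism between induced subgraphs of the former extends to an automorphism of $\Lambda$. Apply this to the $1$-skeleton of $M$.

Let $\mathcal K$ be the set of restrictions to $M$ of automorphisms of $\Lambda$. The images of the cells of $M$ under $\mathcal K$ form a single orbit $\mathcal C$ of $\mathrm{Aut}(\Lambda)$. Let $\mathcal J$ be the bipartite graph whose nodes are the sets $\sigma\in\mathcal C$ and the pairs $(\kappa,\tau)$, where $\kappa\in\mathcal K$ and $\tau$ is a face of $M$. We join $\sigma$ to $(\kappa,\tau)$ if $\sigma\subset\kappa(\tau)$. All $\sigma\in\mathcal C$ have the same degree $j$ in $\mathcal J$, and $j$ depends only on $d$.

The graph $\mathcal J$ is a union of copies of the incidence graph of $M$, one for each $\kappa$. Let $\mathcal U$ be its covering, component by component, which corresponds to the normal closure of the $p$-th powers of the cores. It consists of $p$-fold covers of $M$, glued at cells in the pattern of a tree. Its cycles are the cores of these covers, and each has $\ell_0:=8dp$ steps.

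\paragraph{Lifts.}
Let $q\equiv1\pmod p$ be a large prime, and let $\omega\in\Fq$ have order $p$. Choose vectors $e_u\in\Fq^d$, indexed by the vertices of $M$, any $d$ of which are independent. In the infinite cyclic cover of $M$, give the $t$-th lift of $u$ the vector $\omega^te_u$. For a face $\tau$ of $M$, evaluate all linear functionals on the vectors of a lift of $\tau$. This gives a subspace $H_\tau\subset\Fq^\tau$, which does not depend on the lift and projects bijectively onto $\Fq^\sigma$ for every cell $\sigma\subset\tau$. Consequently, a walk in $M$ from $\sigma$ to $\sigma'$ transports $\Fq^\sigma$ bijectively to $\Fq^{\sigma'}$. This transport has two properties.
\begin{itemize}
\item[(a)] The coordinate at any $u\in\sigma'\setminus\sigma$ is a linear form in the initial coordinates, all of whose coefficients are nonzero.
\item[(b)] If $\sigma'=\sigma$ and the winding number is $t$, the transport is multiplication by $\omega^{t}$.
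\end{itemize}
Let $\Omega$ be the set of families $\alpha=(\alpha_{\kappa,u})$ of permutations of $\Fq$, indexed by $\kappa\in\mathcal K$ and the vertices $u$ of $M$. Put
\[
H^\alpha_{\kappa,\tau}:=\bigl\{x\in\Fq^{\kappa(\tau)}:(\alpha_{\kappa,u}(x_{\kappa(u)}))_{u\in\tau}\in H_\tau\bigr\}.
\]
For each $\alpha$, these sets define a transport along walks in $\mathcal J$. By (b), it is trivial along closed walks that lift to closed walks in $\mathcal U$.

\begin{lem}\label{lem:mono}
Let $q$ be large. If a closed walk in $\mathcal J$ has at most $2\ell_0$ steps and does not lift to a closed walk in $\mathcal U$, then its transport is nontrivial for some $\alpha\in\Omega$.
\end{lem}

\begin{proof}
Replace the lift by a shortest walk in $\mathcal U$ with the same endpoints. It visits strips lying over $\kappa_1,\dots,\kappa_h$, where $1\leq h\leq2\ell_0$ and $\kappa_t\neq\kappa_{t+1}$. Each visit either ends over a different cell of $M$, or has winding number not divisible by $p$.

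Choose $\alpha$ uniformly and transport a fixed initial point. Reveal the permutations only at the values taken at the beginning and end of each visit. We claim that, with probability $1-O(h^2/q)$, each visit ends at a point containing a pair (vertex of $\Lambda$, value) that has not occurred before.

Indeed, by induction the $t$-th visit starts with a pair whose image under the relevant $\alpha_{\kappa_t,u}$ is unrevealed, since $\kappa_t\neq\kappa_{t-1}$. This image is uniform outside a set of size $O(h)$. By (a) or (b), one coordinate of the transported vector is a nonconstant affine function of it, and in case (b) this function is $y\mapsto\omega^ty$ with $\omega^t\neq1$. With probability $1-O(h/q)$, that coordinate is therefore a value whose preimage is unrevealed. The preimage is then new with probability $1-O(h/q)$. This proves the claim, and the final point differs from the initial one.
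\end{proof}

\paragraph{The tile.}
We take all these lifts simultaneously. Consider pairs $(v,f)$, where $v$ is a vertex of $\Lambda$ and $f:\Omega\times\Fq^d\to\Fq$. A \emph{face over $(\kappa,\tau)$} is a set $\{(v,f_v):v\in\kappa(\tau)\}$ such that, for every $\alpha$, the map $y\mapsto(f_v(\alpha,y))_v$ is a bijection from $\Fq^d$ onto $H^\alpha_{\kappa,\tau}$. Let $Y$ be the complex generated by these faces.

The cells of $Y$ are the sets $\{(v,f_v):v\in\sigma\}$, with $\sigma\in\mathcal C$, for which each of the corresponding maps is a bijection onto $\Fq^\sigma$. Such a cell lies in exactly one face over each neighbour of $\sigma$ in $\mathcal J$. So cells and faces form a covering of $\mathcal J$, in which a closed walk lifts to a closed walk exactly when its transport is trivial for all $\alpha$. By Lemma \ref{lem:mono}, the closed walks of at most $2\ell_0$ steps from a cell are the same as in $\mathcal U$. In particular, faces over different pairs $(\kappa,\tau)$ are different sets, and $Y$ is $j$-regular.

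The permutations of $\Omega\times\Fq^d$ that preserve the first coordinate act on $Y$, transitively on the cells over a given $\sigma$. The group $\mathrm{Aut}(\Lambda)$ acts on $\mathcal K$, hence on $\Omega$, and hence on $Y$. So $Y$ is transitive on cells. The map $(v,f)\mapsto v$ is a graph homomorphism to $\Lambda$, which excludes cliques on $d+2$ vertices. Thus $Y$ is a tile.

It remains to count closed non-backtracking walks from a cell $\sigma$. None has length less than $\ell_0$. Those of length $\ell_0$ go around a core and have sign $(-1)^p=-1$. By transitivity there are at least two of them. A walk of length $\ell_0+s$ with $1\leq s<\ell_0$ follows a path of $s$ edges in the incidence graph, goes once around a core, and returns along the same path. There are at most $2j(j+d)^s\leq(dj)^{3s}$ such walks. For $s\geq\ell_0$, the total number of walks of length $\ell_0+s$ is at most $(dj)^{2s}$. Since $\ell_0$ is even,
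\[
\gamma(t)\leq t^{\ell_0}\Bigl(-2+\sum_{s\geq1}\bigl((dj)^3|t|\bigr)^s\Bigr)\leq-t^{\ell_0}
\]
for $|t|\leq\frac12(dj)^{-3}$. This proves Proposition \ref{prop:tiles}. \hfill$\square$

\section{The local structure of $X$}\label{sec:local}

\begin{lem}\label{lem:simple}
With probability $1-O(1/n)$, the complex $X$ has no repeated faces.
\end{lem}

\begin{proof}
Condition on $\pi_i$ and fix a container of colour $i$. If it includes more than $\binom{d^2+d}{d+1}$ conflicts, then their union has more than $d(d+1)$ vertices. We can then list $d+1$ conflicts, each having a vertex outside the preceding ones. Reveal the labels of these conflicts in order, with that vertex last each time. This shows that the event has probability $O(n^{-d-1})$. There are $O(n^d)$ containers. So with probability $1-O(1/n)$ every container of colour $i\geq1$ that includes a conflict is repaired. No face of such a colour is then a conflict, and hence no face occurs in two colours.
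\end{proof}

A \emph{tile path} of length $s$ is a sequence of cells $\sigma_0,\dots,\sigma_s$ together with colours $i_1,\dots,i_s$, such that $i_t\neq i_{t+1}$, and $\sigma_{t-1}\neq\sigma_t$ lie in a common tile of colour $i_t$. The tile paths from $\sigma$ form a tree, the universal cover of the bipartite graph of cells and tiles. Depth in this tree is measured by the number of tiles. Each tile node has an \emph{entry cell}, which is its parent. Its \emph{new vertices} are the vertices of its container outside the entry cell.

\begin{defn}[Good, dirty and exceptional]
A subtree is \emph{clean} if none of its containers includes a conflict and, for each vertex $v$, the nodes whose cell or container includes $v$ form a connected set. A cell $\sigma$ is \emph{$s$-good} if the ball of depth $s$ around it is clean. A colour $i$ is \emph{dirty at $\sigma$} if the branch of depth $9R$ which leaves $\sigma$ through its tile of colour $i$ is not clean. A cell is \emph{exceptional} if more than $2d$ colours are dirty at it. We write $U$ for the set of cells that are not $4R$-good, and $Z$ for the set of exceptional cells.
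\end{defn}

Cleanliness does not refer to a root, and it passes to subtrees. For a subtree rooted at $\sigma$, the connectedness condition says that the sets of new vertices are disjoint from each other and from $\sigma$.

\begin{lem}\label{lem:explore}
For every cell $\sigma$ we have $\mathbb P(\sigma\in U)\leq n^{-1+o(1)}$ and $\mathbb P(\sigma\in Z)\leq n^{-d-1+o(1)}$.
\end{lem}

\begin{proof}
We explore the $m+1$ branches at $\sigma$ to depth $9R$, breadth first. Certain events, called \emph{collisions}, spoil one or two branches, and a spoiled branch is not explored further.

First reveal all labels of the vertices of $\sigma$, which determines one block of each colour. Whenever a block is determined, we reveal one at a time the vertices that carry its remaining labels. If such a vertex has been seen before, we record a collision, and we spoil both the current branch and the branch in which the vertex was first seen. Each such collision has conditional probability $n^{-1+o(1)}$, because only $n^{o(1)}$ vertices are ever seen.

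Now consider a tile node of colour $i$ in an unspoiled branch. The labels of its new vertices in colours other than $i$ are unrevealed, since otherwise a collision would have spoiled the branch. Reveal them. For each cell $\sigma'$ of the tile other than the entry cell, and each $i'\neq i$, they determine the block through the $i'$-labels of $\sigma'$. We record a collision, and spoil the current branch, in each of the following cases.
\begin{enumerate}
\item The container includes a conflict.
\item The block of some $(\sigma',i')$ contains a revealed $i'$-label that does not belong to $\sigma'$.
\item The blocks of $(\sigma',i')$ and $(\sigma'',i')$, with $\sigma'\neq\sigma''$, share an unrevealed label.
\end{enumerate}
Otherwise we reveal the vertices of these blocks as above.

These events have conditional probability $n^{-1+o(1)}$. For (1), every $(d+1)$-subset of the container includes a new vertex, and one of its labels would have to fall into a block determined by the other $d$ vertices. For (2), let $v\in\sigma'$ be a new vertex, and condition on all revealed labels except that of $v$. If the block contains a given label $y$ outside $\sigma'$, then the label of $v$ lies in the block through $y$ and the labels of $\sigma'\setminus\{v\}$. This leaves at most $Q$ choices.

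The same argument applies to (3) if some new vertex lies in exactly one of $\sigma'$ and $\sigma''$. If not, then $\sigma'$ and $\sigma''$ have the same new vertices, and their other vertices lie in the entry cell. So $\sigma'\cup\sigma''$ is a clique in the tile, which forces $|\sigma'\cap\sigma''|=d-1$. Two blocks sharing these $d-1$ labels and one more are equal, and we are in case (2).

It follows that at least $c$ collisions occur with probability at most $n^{-c+o(1)}$, for each fixed $c$. A branch that is never spoiled is clean, and if no collision occurs then the whole ball is clean. An exceptional cell requires at least $d+1$ collisions.
\end{proof}

\begin{lem}\label{lem:apriori}
For large $k$, with probability tending to one, all nontrivial eigenvalues of $A$ lie in $[-3d\sqrt k,3d\sqrt k]$.
\end{lem}

\begin{proof}
We use Garland's method as in \cite{GW16,LLR19}. For a $(d-1)$-set $\rho$, the link of $\rho$ in the colours $1,\dots,m$ before the repairs is a union of $m$ independent uniform perfect matchings. Let $A_\rho$ be its adjacency matrix. By \cite[Theorem 1.3]{Fr08}, the norm of $A_\rho$ on functions of sum zero is at most $2\sqrt m+1$, except with probability $O(n^{-c(m)})$, where $c(m)\to\infty$ as $m\to\infty$. For large $k$ we may take a union bound over $\rho$.

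If $f$ is orthogonal to the coboundaries, then each function $f_\rho(v):=f(v,\rho)$ has sum zero. Furthermore,
\[
\sum_\rho\|f_\rho\|^2=d\|f\|^2,\qquad\sum_{i\geq1}\langle f,A_if\rangle=\sum_\rho\langle f_\rho,A_\rho f_\rho\rangle .
\]
We have $\|A_0\|\leq dj$. By Lemma \ref{lem:explore}, $Z$ is empty with probability tending to one. Each cell then lies in at most $2d$ repaired containers, so the repairs change the operator by at most $4d^2$ in norm. Since $d(2\sqrt m+1)+dj+4d^2\leq3d\sqrt k$ for large $k$, the claim follows.
\end{proof}

\begin{lem}\label{lem:local}
For large $k$ and every $\pi$, every real form $f$ supported on $U$ satisfies
\[
x_-\|f\|^2-C\|\ind_Zf\|^2\leq\langle f,Af\rangle\leq x_+\|f\|^2+C\|\ind_Zf\|^2 .
\]
\end{lem}

\begin{proof}
We prove the upper bound. The lower bound is obtained in the same way from $-A$. Let $g\in(0,g_*)$ satisfy $K(g)=x_+$. For a tile $T$ of colour $i$, the matrix $z_i-A_T$ is positive definite, and its inverse has diagonal $g$. By Cauchy--Schwarz, $\langle f,(z_i-A_T)f\rangle\geq f(\sigma)^2/g$ for each cell $\sigma$ of $T$. That is,
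\begin{equation}\label{eq:schur}
\langle f,A_Tf\rangle\leq\cR_i(g)f(\sigma)^2+z_i\sum_{\sigma'\in T,\ \sigma'\neq\sigma}f(\sigma')^2 .
\end{equation}

Mark the tiles whose containers include a conflict. In the bipartite graph formed by the cells of $U$ and all tiles, repeatedly delete a cell or an unmarked tile that has at most one remaining neighbour. To each deleted tile apply \eqref{eq:schur}, where $\sigma$ is its remaining neighbour at the time of deletion. If it has none, use $A_T\leq z_i$. Bound the operators of the surviving tiles, and of the repaired containers, by $dj\leq z_i$ times the identity on their cells.

We now collect the coefficient of $f(\sigma)^2$. If $\sigma$ is deleted, all but at most one of its tiles contribute $\cR_i(g)$, and the last one contributes at most $z_i=\cR_i(g)+1/g$. The total is at most $K(g)=x_+$.

If $\sigma$ survives, its deleted tiles contribute $\cR_i(g)$. Each surviving tile at $\sigma$ has a dirty colour. Indeed, it starts a non-backtracking path in the surviving graph, which continues until it meets a marked tile. Either this happens within depth $4R+1$, or the path reaches a cell of $U$ at depth $4R+1$, whose ball of depth $4R$ lies in the branch. So for $\sigma\notin Z$ the coefficient is at most
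\[
\sum_i\cR_i(g)+2d\bigl(dj+\max_i|\cR_i(g)|\bigr).
\]
For large $k$ this is at most $K(g)$, because $1/g\geq\sqrt{dk}/2$. For $\sigma\in Z$ the coefficient is at most $C$.
\end{proof}

\section{Bounding the non-backtracking operator}\label{sec:nb}

Let
\[
D:=[-3d\sqrt k,\,x_--\varepsilon]\cup[x_++\varepsilon,\,3d\sqrt k].
\]
For $x\in D$ there is a unique $g=g_x$ with $0<|g|<g_*$, $K(g)=x$ and $K'(g)<0$. It extends analytically to a complex neighbourhood of $D$. Define
\[
W_i:=g^{-1}(z_i-A_i)^{-1}-1,\qquad \mathbf B:=(\ind_{i\neq i'}W_{i'})_{i,i'=0}^m .
\]
The matrix $W_i$ is symmetric, has zero diagonal, and only connects cells in a common tile of colour $i$. Its entries are determined by the $i$-labels. On the coboundaries of a container it acts as a scalar $w_i$. Let $\chi$ be the characteristic polynomial of the scalar matrix $\mathbf N:=(\ind_{i\neq i'}w_{i'})$. By transitivity, $h_i:=\sum_{\sigma'}|W_i(\sigma,\sigma')|^2$ does not depend on $\sigma$.

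\begin{lem}\label{lem:weights}
For large $k$ there are $\delta>0$ and $\theta\in[1/2,1)$ such that, for all complex $x$ within distance $\delta$ of $D$,
\begin{equation}\label{eq:weights}
\sum_{\sigma'}|W_i(\sigma,\sigma')|\leq\frac1{2d+2},\qquad\sum_{i_1\neq i_2\neq\dots\neq i_s}h_{i_1}\cdots h_{i_s}\leq C\theta^{2s},\qquad|\chi(1)|\geq\frac1C .
\end{equation}
Moreover, let $Af=xf$ and put $\mathbf f:=(g(z_i-A_i)f)_{i=0}^m$. If no container of $\sigma$ includes a conflict, then $\sum_if_i(\sigma)=mf(\sigma)$ and $(\mathbf B\mathbf f)(\sigma)=\mathbf f(\sigma)$.
\end{lem}

\begin{proof}
By the Neumann series, the first sum is $O(|g|)$, with a constant depending only on $d$ and $j$.

For real $g$, differentiating $G_i(z_i(g))=g$ gives $1+h_i=-G_i'(z_i)/g^2=1/(1-g^2\cR_i'(g))$. Hence
\[
\sum_i\frac{h_i}{1+h_i}=1+g^2K'(g)<1 .
\]
So the nonnegative matrix $(\ind_{i\neq i'}h_{i'})$ strictly decreases every entry of the positive vector $(1/(1+h_i))_i$. The second bound follows by continuity and compactness.

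Let $j_i$ be the degree of $Y_i$. Then $1/(1+w_i)=g(z_i-j_i)$, and $g\sum_iz_i=m+gx$ by \eqref{eq:K}. Therefore
\[
\chi(1)=\Bigl(1-\sum_i\frac{w_i}{1+w_i}\Bigr)\prod_i(1+w_i)=g\,(x-k)\prod_i(1+w_i)\neq0 .
\]

Finally, at $\sigma$ we have $\sum_iA_if=xf$, so that $\sum_if_i=mf$. Since $W_if_i=f-f_i$ everywhere, we get $\sum_{i'\neq i}W_{i'}f_{i'}=f_i$ at $\sigma$.
\end{proof}

A \emph{random form} is a function $F(\pi,\sigma)$ which is antisymmetric in $\sigma$ and takes values in a finite-dimensional Hilbert space. For a vertex $u$ and $\mathbf v=(v_0,\dots,v_m)\in[n]^{m+1}$, let $\pi^{u,\mathbf v}$ be obtained by exchanging the $i$-labels of $u$ and $v_i$, for each $i$. The map $\pi\mapsto\pi^{u,\mathbf v}$ is a measure-preserving involution. We add the total influence of the vertices to the $L^2$-norm, and set
\begin{equation}\label{eq:norm}
\nn{F}^2:=\E\|F\|^2+\sum_{u\in[n]}\frac1{n^{m+1}}\sum_{\mathbf v}\E\bigl\|F(\pi)-F(\pi^{u,\mathbf v})\bigr\|^2 .
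\end{equation}
For a vector of random forms, we add the squares of these norms. The main estimate of the paper is the following.

\begin{prop}\label{prop:key}
Let $\mathbf F=(F_i)_{i=0}^m$ and $\widetilde{\mathbf F}=(\widetilde F_i)_{i=0}^m$ be vectors of random forms that vanish on cells that are not $2R$-good. Then, uniformly for $x$ within distance $\delta$ of $D$,
\[
\bigl|\E\langle\mathbf F,\chi(\mathbf B)\mathbf B^R\widetilde{\mathbf F}\rangle\bigr|\leq CR^2\theta^R\,\nn{\mathbf F}\,\nn{\widetilde{\mathbf F}} .
\]
\end{prop}

The proof separates the labels along a path from the rest of $\pi$, and then puts them back one step at a time from each end. We begin with the necessary definitions.

\begin{defn}[Decorated paths]
A \emph{decorated vertex} is an element of $\mathcal V:=[n]^{m+2}$, consisting of a name and $m+1$ labels. A \emph{decorated cell} is a set of $d$ decorated vertices that differ pairwise in every coordinate. Two distinct decorated cells $\xi,\xi'$ are \emph{$i$-neighbours} if their sets of $i$-labels are cells of a common copy of $Y_i$, and any $i$-label that they share belongs to a common decorated vertex. We then define $W_i(\xi,\xi')$ through these labels.

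A \emph{decorated path} of length $s$ consists of colours $i_0\neq i_1\neq\dots\neq i_s$ and decorated cells $\xi_0,\dots,\xi_s$ such that $\xi_{t-1}$ and $\xi_t$ are $i_t$-neighbours. Its \emph{mass} and \emph{weight} are
\[
\mu:=n^{-(m+1)d}\prod_{t=1}^sn^{-(m+1)|\xi_t\setminus\xi_{t-1}|},\qquad W:=\prod_{t=1}^sW_{i_t}(\xi_{t-1},\xi_t).
\]
It is \emph{generic} if each decorated vertex occurs only in consecutive cells, and distinct decorated vertices differ in every coordinate.
\end{defn}

Each decorated vertex created by a step has one prescribed label and $m+1$ free coordinates, so the mass averages over the free coordinates. Mass, weight and genericity are invariant under reversal of the steps. Orientations of the cells are chosen arbitrarily, and they cancel in all products below.

To \emph{force} a decorated vertex in $\pi$ is to compose each $\pi_i$ with the transposition that gives its name the prescribed $i$-label. Let $J$ be a set of decorated vertices that differ pairwise in every coordinate. Forcing all of them gives permutations $\pi^J$, which do not depend on the order of the operations. Indeed, in each colour an unforced vertex obtains its label as follows: start from its old label and, as long as the current label is prescribed to a name in $J$, pass to the old label of that name. We use two elementary properties.
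\begin{itemize}
\item[(F1)] $\pi^J$ is uniform among the permutations that agree with $J$. Each of its values therefore has $(n(n-1)\cdots(n-|J|+1))^{m+1}$ times the unconditional probability.
\item[(F2)] Let $J'$ be $J$ without the decorated vertex named $u$. Given $\pi^J$, the permutations $\pi^{J'}$ are distributed as $(\pi^J)^{u,\mathbf v}$, where the $v_i$ are independent and uniform outside the names in $J'$.
\end{itemize}
A generic decorated path with vertex set $J$ has mass $n^{-(m+1)|J|}$, and its names form a tile path in $\pi^J$. Conversely, consider a tile path in $\pi$ in which each vertex occurs only in consecutive cells. With its labels and a choice of $i_0$, it is a generic decorated path. So (F1) converts a $\mu$-weighted sum over generic decorated paths into the expectation of a sum over such tile paths. If the length is at most $2R$, each term acquires a factor in $[1-CR^2/n,1]$.

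For a decorated path, let $J_s$ be the set of decorated vertices in $\xi_0,\dots,\xi_s$. Put
\[
f_s:=\ind\{(\xi_0,\dots,\xi_s)\text{ is generic}\}\,F_{i_0}(\pi^{J_s},\xi_0),\qquad\nabla f_s:=f_s-f_{s-1},\qquad f_{-1}:=0,
\]
where $F_{i_0}$ is evaluated at the names of $\xi_0$.

\begin{lem}\label{lem:incr}
For $0\leq s\leq2R$ we have $\sum\mu\,\E|\nabla f_s|^2\leq C\nn{\mathbf F}^2$, where the sum is over all decorated paths of length $s$.
\end{lem}

\begin{lem}\label{lem:annealed}
Let $\mathfrak W_i$ be the operator on forms on decorated cells with kernel $n^{-(m+1)|\xi'\setminus\xi|}W_i(\xi,\xi')$, and let $\mathfrak B:=(\ind_{i\neq i'}\mathfrak W_{i'})$. Then $\|\mathfrak B\|\leq C$, and for $0\leq s\leq R$,
\[
\|\chi(\mathfrak B)\mathfrak B^s\|\leq C2^{-s}+n^{-1/2+o(1)} .
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:key} assuming the two lemmas]
Normalize $\nn{\mathbf F}=\nn{\widetilde{\mathbf F}}=1$, and let $R\leq\ell\leq R+m+1\leq2R$. For a decorated path of length $\ell$, define $\tilde f_t$ like $f_t$, but from the last $t$ steps and the form $\widetilde F_{i_\ell}$ evaluated at $\xi_\ell$. Lemma \ref{lem:incr} applies to it by reversal, at the cost of a constant factor for the sums over the two boundary colours.

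Along a tile path of length $\ell$ from a $2R$-good cell, each vertex occurs only in consecutive cells. So (F1) gives
\[
\E\langle\mathbf F,\mathbf B^\ell\widetilde{\mathbf F}\rangle=\sum\mu W\,\E\langle f_\ell,\tilde f_\ell\rangle+O(n^{-1/2})=\sum_{s,t=0}^\ell S_\ell(s,t)+O(n^{-1/2}),
\]
where
\[
S_\ell(s,t):=\sum\mu W\,\E\langle\nabla f_s,\nabla\tilde f_t\rangle
\]
and the unlabelled sums run over all decorated paths of length $\ell$. For the error we used that the absolute row and column sums of $\mathbf B^\ell$ are $n^{o(1)}$.

Suppose first that $s+t\geq\ell$. Write $W=W'W''$, where $W'$ collects the first $\ell-t$ steps and $W''$ the last $t$ steps. By Cauchy--Schwarz,
\[
|S_\ell(s,t)|^2\leq\Bigl(\sum\mu|W''|^2\,\E|\nabla f_s|^2\Bigr)\Bigl(\sum\mu|W'|^2\,\E|\nabla\tilde f_t|^2\Bigr).
\]
In the first factor, $\nabla f_s$ does not depend on the last $\ell-s$ steps, and by \eqref{eq:weights} summing over them gives at most $C\theta^{2(\ell-s)}$. Each of the other $s+t-\ell$ factors of $W''$ has modulus at most $1/(2d+2)\leq\theta$. By Lemma \ref{lem:incr}, the first factor is at most $C\theta^{2t}$. In the second factor, summing over the first $\ell-t$ steps gives the bound $C\theta^{2(\ell-t)}$. Hence
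\begin{equation}\label{eq:overlap}
|S_\ell(s,t)|\leq C\theta^\ell\qquad(s+t\geq\ell).
\end{equation}

Now suppose that $s+t<\ell$. Neither increment depends on the $\ell-s-t$ middle steps. Give each decorated cell the measure $n^{-(m+1)d}$. Let $\Phi_s(i,\xi)$ be the sum of $n^{(m+1)d}\mu W\,\nabla f_s$ over the decorated paths of length $s$ that end with $(i_s,\xi_s)=(i,\xi)$. Define $\widetilde\Phi_t(i,\xi)$ in the same way from $\nabla\tilde f_t$ and the paths of length $t$ that begin with $(i,\xi)$. These functions do not depend on $\ell$, and
\begin{equation}\label{eq:gap}
S_\ell(s,t)=\E\langle\Phi_s,\mathfrak B^{\ell-s-t}\widetilde\Phi_t\rangle .
\end{equation}
By Cauchy--Schwarz, \eqref{eq:weights} and Lemma \ref{lem:incr}, we have $\E\|\Phi_s\|^2\leq C\theta^{2s}$ and $\E\|\widetilde\Phi_t\|^2\leq C\theta^{2t}$.

Finally, sum over $\ell$ with the coefficients of $\chi$. A pair with $s+t<R$ contributes
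\[
\E\langle\Phi_s,\chi(\mathfrak B)\mathfrak B^{R-s-t}\widetilde\Phi_t\rangle=O(\theta^R),
\]
by Lemma \ref{lem:annealed} and $\theta\geq1/2$. For a pair with $s+t\geq R$, either \eqref{eq:overlap} applies, or \eqref{eq:gap} holds with an exponent of at most $m+1$. In both cases the contribution is $O(\theta^R)$. There are $O(R^2)$ pairs, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:incr}]
Fix $i_0$ and write $F=F_{i_0}$. The case $s=0$ follows from (F1). Let $s\geq1$.

Consider first the paths that are generic up to step $s-1$ but not up to step $s$. For them $|\nabla f_s|=|f_{s-1}|$. If $f_{s-1}\neq0$, then the initial cell is $2R$-good in $\pi^{J_{s-1}}$. So the prescribed $i_s$-labels of $\xi_s\setminus\xi_{s-1}$ differ from all $i_s$-labels in $J_{s-1}$. Genericity can then fail only through a free coordinate, which has relative mass $O(R/n)$. By (F1), these paths contribute at most $n^{-1+o(1)}\E\|F\|^2$.

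For a generic path, order the at most $d$ decorated vertices of $\xi_s\setminus\xi_{s-1}$ by their $i_s$-labels, and force them one at a time. Then $|\nabla f_s|^2$ is at most $d$ times the sum of the squared increments. In the increment for one of them, say with name $u$, sum out the free coordinates of the later ones, and apply (F2) and then (F1). A given tile node allows only boundedly many choices of the labels of $\xi_s$. So the total contribution is at most
\begin{equation}\label{eq:mult}
C\sum_\sigma\sum_u\frac1{n^{m+1}}\sum_{\mathbf v}\E\Bigl[\nu(\pi,\sigma,u,\mathbf v)\,\bigl|F(\pi,\sigma)-F(\pi^{u,\mathbf v},\sigma)\bigr|^2\Bigr].
\end{equation}
Here $\nu$ counts the pairs formed by a tile path of length $s-1$ from $\sigma$ in $\pi$ and a next colour $i_s$, such that $u$ is a new vertex of the resulting tile node and none of $u,v_0,\dots,v_m$ lies on the path.

Every such pair also defines a tile node in $\pi^{u,\mathbf v}$, because the vertices of the path keep their labels. There $v_{i_s}$ is a new vertex of that node. If the difference in \eqref{eq:mult} is nonzero, then $\sigma$ is $2R$-good in $\pi$ or in $\pi^{u,\mathbf v}$. In a clean ball, each vertex is new at no more than one node. So $\nu\leq1$ in the first case and $\nu\leq m+1$ in the second. Thus \eqref{eq:mult} is at most $C\nn F^2$.
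\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:annealed}]
The bound $\|\mathfrak B\|\leq C$ follows from \eqref{eq:weights} and Schur's test.

We work in the space of all antisymmetric functions on $\mathcal V^d$. Let $\ind_*$ be the projection onto decorated cells, and let $\ind_i$ be the projection onto tuples with distinct $i$-labels. The formula for $\mathfrak W_i$ makes sense on the latter tuples. It defines an operator $\mathfrak W_i'=\ind_i\mathfrak W_i'\ind_i$ with a symmetric kernel and norm at most $1/(2d+2)$, and $\mathfrak W_i=\ind_*\mathfrak W'_i\ind_*$.

Let $E_a$ be the average over the $a$-th decorated vertex, and let $P:=\sum_aE_a$. On antisymmetric functions $E_aE_b=0$ for $a\neq b$, and $P$ is the orthogonal projection onto the coboundaries. Extend a tuple to its whole block of colour $i$, choosing the free coordinates uniformly. A coboundary restricts to a coboundary on this block. Averaging over the extension gives
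\begin{equation}\label{eq:cob}
\mathfrak W_i'P=w_i\ind_iP,\qquad P\,\mathfrak W_i'=w_iP\ind_i .
\end{equation}
Starting from a decorated cell, fresh uniform coordinates create a repetition with probability $O(1/n)$. By Schur's test, $(1-\ind_*)P\ind_*$ and $(1-\ind_*)\mathfrak W_i'\ind_*$ therefore have norm $O(n^{-1/2})$. Put
\[
\mathfrak W_i^\circ:=(1-P)\mathfrak W_i'(1-P),\qquad\mathfrak B^\circ:=(\ind_{i\neq i'}\mathfrak W^\circ_{i'}).
\]
Then \eqref{eq:cob} yields $(w_iP+\mathfrak W_i^\circ)\ind_*=\mathfrak W_i+O(n^{-1/2})$. Hence, for $s\leq2R$,
\[
\mathfrak B^s\ind_*=\bigl(\mathbf N^s\otimes P+(\mathfrak B^\circ)^s(1-P)\bigr)\ind_*+O(n^{-1/2+o(1)}).
\]
By the Cayley--Hamilton theorem, $\chi(\mathbf N)=0$. So it remains to prove $\|(\mathfrak B^\circ)^s\|\leq C2^{-s}$.

Let $E_{a,i}$ be the average over all coordinates of the $a$-th decorated vertex except its $i$-label. The projections $\Pi_{a,i}:=E_{a,i}-E_a$ commute, and $\Pi_{a,i}\Pi_{a,i'}=0$ for $i\neq i'$. Define
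\[
\Pi_i:=1-\prod_{a=1}^d(1-\Pi_{a,i}).
\]
This projection preserves antisymmetry and commutes with $P$, and $\sum_i\Pi_i\leq\sum_{a,i}\Pi_{a,i}\leq d$. If $Pf=0$ and $\Pi_if=0$, then $E_{a,i}f=0$ for all $a$. Every term of $\mathfrak W_i'f$ averages over the free coordinates of at least one entry, so $\mathfrak W_i'f=0$. By symmetry of the kernel, $\mathfrak W_i^\circ=\Pi_i\mathfrak W_i^\circ\Pi_i$.

Let $\boldsymbol\Pi:=\mathrm{diag}(\Pi_i)$, so that $\mathfrak B^\circ=\mathfrak B^\circ\boldsymbol\Pi$. The operator matrix $(\Pi_i\Pi_{i'})_{i,i'}$ has norm $\|\sum_i\Pi_i\|\leq d$. Removing its diagonal costs at most $1$. Therefore
\[
\|\boldsymbol\Pi\mathfrak B^\circ\boldsymbol\Pi\|\leq(d+1)\max_i\|\mathfrak W_i^\circ\|\leq\tfrac12,
\]
which gives the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:conf}}

By Lemmas \ref{lem:simple} and \ref{lem:apriori}, it suffices to show that with probability tending to one $A$ has no eigenvalue in $D$. For $x_0\in D$ put
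\[
e(x):=\exp(-\beta|x-x_0|),\qquad\Xi:=\E\,\mathrm{Tr}\,e(A)^2 .
\]

\begin{prop}\label{prop:count}
Uniformly in $x_0\in D$, we have $\Xi\leq n^{-1+o(1)}$.
\end{prop}

The set $D$ is covered by $O(\beta)$ intervals of radius $1/\beta$ with centres $x_0\in D$. An eigenvalue in such an interval contributes at least $\exp(-2)$ to the corresponding trace. So Proposition \ref{prop:count} bounds the expected number of eigenvalues in $D$ by $n^{-1+o(1)}$, and the theorem follows.

To prove the proposition, we regard a function of $A$ as a random form whose value at $\sigma$ is the row $\sigma$. Then $\|\cdot\|$ is the Hilbert--Schmidt norm. We first bound the influences.

\begin{lem}\label{lem:energy}
\begin{enumerate}
\item If $|\varphi|\leq Ce$ and $|\varphi(x)-\varphi(y)|\leq C\beta|x-y|(e(x)+e(y))$ for all $x,y$, then $\nn{\varphi(A)}^2\leq C\beta^2\Xi$.
\item For every random form $F$ we have $\nn{A_iF}\leq C\nn F$.
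\item If $s\leq4R$ and $G$ is the set of $s$-good cells, then $\nn{\ind_GF}^2\leq CR\nn F^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Primes denote evaluation at $\pi^{u,\mathbf v}$. The row $\sigma$ of $A$, or of $A_i$, is determined by the labels of the vertices in the $m+1$ containers of $\sigma$. So it is unchanged unless one of $u,v_0,\dots,v_m$ is among these boundedly many vertices. By symmetry the same holds for the column $\sigma$. Summing over $u$ and averaging over $\mathbf v$, we get for every $\pi$ and $F$
\begin{equation}\label{eq:sens}
\sum_u\frac1{n^{m+1}}\sum_{\mathbf v}\|(A-A')F\|^2\leq C\|F\|^2,
\end{equation}
and likewise for $A_i$. Writing $A_iF-A_i'F'=(A_i-A_i')F+A_i'(F-F')$ gives (2).

For (1), let $(\lambda_a,\psi_a)$ and $(\lambda_b',\psi'_b)$ be orthonormal eigensystems of $A$ and $A'$. Then
\begin{align*}
\|\varphi(A)-\varphi(A')\|^2&=\sum_{a,b}|\varphi(\lambda_a)-\varphi(\lambda_b')|^2\langle\psi_a,\psi_b'\rangle^2\\
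&\leq C\beta^2\bigl(\|(A-A')e(A)\|^2+\|(A-A')e(A')\|^2\bigr).
\end{align*}
The last two terms have the same expectation, and \eqref{eq:sens} applies.

For (3), suppose that $\sigma\notin G$. This is witnessed by the containers along at most two tile paths, which together have at most $CR$ vertices. So $\sigma\notin G'$ unless one of $u,v_0,\dots,v_m$ is among them. At $\sigma$ we have
\[
|\ind_GF-\ind_{G'}F'|^2\leq2|F-F'|^2+2\,\ind_{G'\setminus G}|F|^2+2\,\ind_{G\setminus G'}|F'|^2 .
\]
The last two terms again have the same expectation. After summing over $u$ and averaging over $\mathbf v$, the indicator $\ind_{G'\setminus G}$ contributes at most $CR$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
We may assume that $\Xi\geq1/n$. Put
\[
F:=\bigl(e(A)-\exp(-\beta\delta/2)\bigr)_+ .
\]
Only eigenvalues within distance $\delta/2$ of $x_0$ contribute to $F$. Eigenvalues at distance more than $(d+2)/\log n$ from $x_0$ contribute less than $n^{-2}$ in total to $\mathrm{Tr}\,e(A)^2$. Hence
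\begin{equation}\label{eq:approx}
\E\|F\|^2=(1+o(1))\Xi,\qquad\E\|(A-x_0)F\|^2=o(\Xi).
\end{equation}

We first show that $F$ is concentrated on $U$. For complex $x$ within distance $\delta$ of $x_0$, define an operator on forms by
\[
T(x)f:=\frac1{m\chi(1)}\sum_{i=0}^m\bigl(\chi(\mathbf B)\mathbf B^R\mathbf f\bigr)_i,\qquad\mathbf f=(g(z_i-A_i)f)_{i=0}^m ,
\]
where all coefficients are evaluated at $x$. It depends analytically on $x$. By Lemma \ref{lem:weights}, if $Af=xf$, then $T(x)f=f$ outside $U$. Cauchy's formula therefore gives
\[
\ind_{U^c}F=\frac1{2\pi\mathrm i}\oint_{|\zeta-x_0|=\delta}\ind_{U^c}T(\zeta)(\zeta-A)^{-1}F\,\mathrm d\zeta .
\]
Let $G$ be the set of $2R$-good cells. Every tile path of length at most $2R$ from a cell outside $U$ ends in $G$. So
\[
\|\ind_{U^c}F\|^2=\frac1{2\pi\mathrm i}\oint\frac{\langle\mathbf F,\chi(\mathbf B)\mathbf B^R\widetilde{\mathbf F}\rangle}{m\chi(1)}\,\mathrm d\zeta ,
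\]
where
\[
F_i:=\ind_{U^c}F,\qquad\widetilde F_i:=\ind_G\,g(z_i-A_i)(\zeta-A)^{-1}F .
\]
Both $F$ and $(\zeta-A)^{-1}F$ satisfy the hypothesis of Lemma \ref{lem:energy}(1), since $|\zeta-x|\geq\delta/2$ on the spectral support of $F$. By that lemma, $\nn{\mathbf F}^2+\nn{\widetilde{\mathbf F}}^2\leq CR\beta^2\Xi$. Proposition \ref{prop:key} now yields
\begin{equation}\label{eq:conc}
\E\|\ind_{U^c}F\|^2\leq CR^3\beta^2\theta^R\,\Xi=o(\Xi).
\end{equation}

By \eqref{eq:approx} and \eqref{eq:conc},
\[
\E\|\ind_UF\|^2=(1+o(1))\Xi,\qquad\E\langle\ind_UF,(x_0-A)\ind_UF\rangle=o(\Xi).
\]
Suppose that $x_0\geq x_++\varepsilon$. Apply Lemma \ref{lem:local} to each column of $\ind_UF$. Every row of $F$ has norm at most $1$, so
\[
\langle\ind_UF,(x_0-A)\ind_UF\rangle\geq\varepsilon\|\ind_UF\|^2-C|Z| .
\]
Taking expectations gives $\Xi\leq C\,\E|Z|$, which is at most $n^{-1+o(1)}$ by Lemma \ref{lem:explore}. If $x_0\leq x_--\varepsilon$, we use the other inequality of Lemma \ref{lem:local} in the same way.
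\end{proof}

\end{document}
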